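\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{tm}{Theorem}[section]
\newtheorem{df}[tm]{Definition}
\newtheorem{rem}[tm]{Remark}
\newtheorem{pro}[tm]{Proposition}
\newtheorem{lm}[tm]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\Log}{\mathrm{Log}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\pa}{\partial}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}

\begin{document}

\title[Ooguri--Vafa integrality in all genera]{Basic Discs and Ooguri--Vafa Integrality in All Genera for Lagrangians in Calabi--Yau Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a symplectic Calabi--Yau threefold and $L$ a connected spin Lagrangian submanifold of Maslov class zero. Following Ekholm and Shende, we count holomorphic curves of all genera with boundary in $L$ in the HOMFLYPT skein module of $L$. We show that, up to any area bound and after dividing by the closed curves, the count equals the contribution of finitely many standard discs placed along a framed link in $L$. The Ooguri--Vafa integrality and finiteness conjecture follows when $L$ embeds in an integral homology sphere, and its refinement by Labastida, Mari\~no and Vafa follows when $L$ is a solid torus. No symmetry of $(X,L)$ is assumed. From the foundations of the theory we take as input six formal properties of the count, and the theorems hold for any count with these properties.
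\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Ooguri and Vafa \cite{OV} predicted that the rational numbers counting bordered holomorphic curves in a Calabi--Yau threefold are governed by integers, finitely many in each relative homology class. Labastida, Mari\~no and Vafa \cite{LMV} sharpened the prediction. To make such statements meaningful, Liu \cite{Liu} constructed Kuranishi structures on the moduli spaces of bordered stable maps of all genera. She extracted numbers in the presence of a circle action and asked how to do without one. Ekholm and Shende \cite{ES1,ES2} answered this for Maslov zero Lagrangians in Calabi--Yau threefolds. The codimension one boundaries of the moduli spaces match the HOMFLYPT skein relations, so the count is invariant when each curve is recorded by the skein class of its boundary. The orientations are worked out in \cite{Pk}.

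The prediction thus becomes a question about every pair $(X,L)$. Its closed counterpart, the Gopakumar--Vafa conjecture, is a theorem of Ionel and Parker \cite{IP} and of Doan, Ionel and Walpuski \cite{DIW}. With boundary, the all-genus results we know of concern geometries whose invariants can be computed. These include link conormals, by \cite{ES4} combined with \cite{LP,LPZ}, and toric branes \cite{Yu}. There is also a stronger expectation, suggested by the knots--quivers correspondence \cite{KRSS}, that all curves are generated by multiple covers of linked basic discs \cite{EKL}. Skein-valued formulas of this kind have been found in examples \cite{ELN,GL}. This paper treats a general pair.

\subsection{Main results}

Let $(X,\omega)$ be a symplectic Calabi--Yau threefold and $L$ an oriented spin Lagrangian of Maslov class zero, with a bounding chain as in \cite{ES1}. Fix $E>0$, and fix a compatible almost complex structure $J$ which is reversed by an antisymplectic reflection in $L$, defined near $L$. Assume that the $J$-holomorphic curves of area at most $E$ stay in a compact set. If $X$ is compact, such $J$ exist and $E$ is arbitrary. The count of possibly disconnected curves of all genera is
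\[
Z=1+\sum_{0<\omega(\beta)\le E}Z_\beta T^\beta,\qquad \beta\in H_2(X,L;\Z),\quad Z_\beta\in\Sk(L).
\]
Terms of area greater than $E$ are discarded throughout. The skein variables are $a$ and $z=q^{1/2}-q^{-1/2}$, and we put $\{d\}=q^{d/2}-q^{-d/2}$. After a generic perturbation of $J$ the closed curves contribute a scalar factor $Z^{\rm cl}$. Set $Z^{\rm op}=Z/Z^{\rm cl}$.

We use the count only through properties (A1)--(A6) of Section~\ref{axioms}, and \emph{these are hypotheses of all the theorems below}. They are the basic properties of the Ekholm--Shende count, in a form localized to open subsets of $X$. We do not reprove these foundations. Remark~\ref{status} says which parts are stated in the literature.

The multiple covers of a standard disc contribute the skein dilogarithm
\[
\Psi(x)=\exp\Big(\sum_{d\ge1}\frac{(-1)^{d-1}}{d\{d\}}P_d\,x^d\Big),
\]
where $P_d$ is the $d$-th power sum in the skein of the solid torus. A spin structure assigns a sign $\sigma(K)$ to each framed knot $K$. A \emph{spin embedding} of $3$-manifolds is an embedding that preserves orientations and spin structures.

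\begin{tm}\label{main}
Let $j:L\to H$ be a spin embedding into a connected $3$-manifold, for instance the identity if $L$ is connected. There are a framed link $K_1\cup\dots\cup K_r\subset H$, classes $\beta_i\in H_2(X,L;\Z)$ of positive area with $j_*\pa\beta_i=[K_i]$, and integers $k_i$, such that $j_*Z^{\rm op}$ is obtained by placing $\Psi\big(\sigma(K_i)a^{k_i}T^{\beta_i}\big)$ along each $K_i$.
\end{tm}

No bound on the genus is imposed, yet the link is finite. In particular the genus expansion of $Z^{\rm op}$ in each class sums to a combination of links with coefficients rational in $q^{1/2}$.

In an integral homology sphere, a framed link with total self-linking number $f$ has the \emph{abelian evaluation} $\ev=q^{f/2}$, where $a=q^{1/2}$. This is the theory of a single brane, and it turns $Z$ into a numerical series.

\begin{tm}\label{ov}
Suppose that $L$ has a spin embedding into an integral homology sphere. Then
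\[
\ev(Z^{\rm op})=\exp\Big(\sum_{d\ge1}\ \sum_{\beta}\ \sum_{m\in\Z}N_{\beta,m}\frac{q^{dm/2}}{d\{d\}}T^{d\beta}\Big),
\]
where the $N_{\beta,m}$ are integers, and only finitely many with $\omega(\beta)\le E$ are nonzero. Those with $\pa\beta\ne0$ are deformation invariants.
\end{tm}

If $L$ is a solid torus, regard $P_d$ and its orientation reverse $P_{-d}$ as the power sums of two alphabets $\bx_+$ and $\bx_-$. Let $s_\lambda[z\bx]$ be the Schur function with each $p_d$ replaced by $\{d\}p_d$. Let $\Exp(F)=\exp\sum_d\psi_d(F)/d$, with inverse $\Log$, where $\psi_d$ raises $q^{1/2}$, $a$, $T^\beta$ to the $d$-th power and sends $p_k$ to $p_{dk}$.

\begin{tm}\label{lmov}
Suppose that $L$ is a solid torus, with the spin structure induced from the standard solid torus in $S^3$. Then
\[
Z^{\rm op}=\Exp\Big(\frac1{z^2}\sum_{\beta,\lambda,\mu}n_{\beta,\lambda,\mu}\,s_\lambda[z\bx_+]\,s_\mu[z\bx_-]\,T^\beta\Big),
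\]
where the sum is finite and $n_{\beta,\lambda,\mu}\in\Z[z^2,a^{\pm1}]$.
\end{tm}

Other spin structures only change the signs of the $T^\beta$.

The proof of Theorem~\ref{main} is an induction on the largest multiplicity $n$ with which a curve can be covered. At each stage the failure of the theorem is a sum of obstructions, one for each embedded curve of area at most $E/n$. Suitably normalized, the obstruction depends only on the topological type of the curve and on its boundary link. Every bordered surface other than the disc appears when the boundary of a simpler one crosses itself, and this makes all obstructions vanish. No multiple cover contribution is needed except that of the disc.

The localization to neighborhoods of embedded curves, and their comparison across folds, are ideas of \cite{IP}. The use of currents to avoid a genus bound comes from \cite{DW,DIW}. Arguing from formal properties of a count follows the viewpoint of \cite{Pa}. The algebraic inputs are the skein pentagon relation \cite{Hu,Na} and the integrality theorems of \cite{KS,LPZ,Me}. The new ingredients are the obstruction, which remains additive although the boundaries of infinitely many curves may be linked, and the reduction to discs by boundary crossings.

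\section{Skein-Valued Curve Counts}

\subsection{Skein modules}

Let $H$ be an oriented $3$-manifold. Take the $\Q[a^{\pm1},z]$-module spanned by isotopy classes of framed oriented links in $H$, modulo
\[
K_+-K_-=zK_0,\qquad z\,(K\sqcup\bigcirc)=(a-a^{-1})K,
\]
and the rule that a positive twist of the framing multiplies by $a$. Complete it $z$-adically and invert $z$. The result is $\Sk(H)$. We regard $q^{1/2}$ as an element of $1+z\Q[[z]]$.

Elements supported in disjoint open sets have a union, written $\sqcup$. If $H$ is a thickened surface then $\Sk(H)$ is an algebra, with the left factor on top. If $H$ embeds in $\R^3$, no nonzero element of $\Z[a^{\pm1}]$ annihilates a link. This follows by evaluating the HOMFLYPT polynomial at $a=q^{m/2}$ for large $m$.

Closed braids in the solid torus span a copy of the ring of symmetric functions \cite{Tu,MoS}. We write $W_\lambda$ and $P_d$ for the Schur functions and power sums. A positive twist multiplies $W_\lambda$ by $a^{|\lambda|}q^{\kappa_\lambda/2}$, where $\kappa_\lambda$ is twice the sum of the contents of $\lambda$.

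\subsection{Properties of the count}\label{axioms}

A \emph{target} consists of a symplectic $6$-manifold $(X,\omega)$, not necessarily compact; a properly embedded oriented spin Lagrangian $L$ with $c_1(X,L)=0$; and a bounding chain. By the last we mean the admissible brane data of \cite[Section 2]{ES1}, which define the linking number of a curve with $L$. Such data restrict to open subsets, so an open subset of a target is a target. They exist whenever $H^3(X;\Z)=0$ and $H^2(L;\Z)=0$.

A compatible $J$ is \emph{$E$-proper} if one compact set contains the images of all nonconstant $J$-holomorphic maps $(\Sigma,\pa\Sigma)\to(X,L)$ of area at most $E$, with $\Sigma$ compact and connected.

\begin{df}\label{count}
A \emph{count} assigns to each target with an $E$-proper $J$ a finite sum $Z=1+\sum_{0<\omega(\beta)\le E}Z_\beta T^\beta$ with $Z_\beta\in\Sk(L)$, compatibly with decreasing $E$, such that the following hold.
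\begin{enumerate}
\item[(A1)] $Z$ is invariant under isomorphisms and under rescaling $\omega$ and $E$ together. If an open set $U$ contains all holomorphic maps of area at most $E$, then $Z(X)$ is the image of $Z(U)$.
\item[(A2)] $Z(U_1\sqcup U_2)=Z(U_1)\sqcup Z(U_2)$.
\item[(A3)] $Z$ is constant along paths $(\omega_t,J_t)$ which are $E$-proper uniformly in $t$ and have $[\omega_t]\in H^2(X,L;\R)$ constant.
\item[(A4)] Suppose that every nonconstant map of area at most $E$ has area greater than $E/2$ and is a regular embedding, meeting $L$ only along its boundary. Then
\[
Z=1+\sum_C s(C)\,a^{k(C)}z^{-\chi(C)}\,\pa C\ T^{[C]}.
\]
Here $s(C)=\pm1$ is the orientation sign, and $k(C)\in\Z$ is the linking number with $L$ relative to a chosen framing of $\pa C$. Both are constant in continuously framed families of regular curves, also when two boundary strands cross.
\item[(A5)] Changing the spin structure by $\alpha\in H^1(L;\Z_2)$ multiplies $Z_\beta$ by $(-1)^{\alpha(\pa\beta)}$. Changing the bounding chain multiplies $Z_\beta$ by $a^{c(\beta)}$ for a homomorphism $c:H_2(X,L;\Z)\to\Z$.
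\item[(A6)] Let $X=\C^3$ with its standard structure,
\[
L=\{|w_1|^2-1=|w_2|^2=|w_3|^2,\ w_1w_2w_3\in\R_{\ge0}\},
\]
and $D=\{(w_1,0,0):|w_1|\le1\}$. Then $Z$ is $\Psi\big(\varepsilon\sigma(K)a^kT^{[D]}\big)^{\pm1}$ placed along $K=\pa D$, for some framing, some integer $k$ and some sign $\varepsilon$.
\end{enumerate}
\end{df}

By (A5), $\varepsilon$ may be taken independent of the spin structure and bounding chain. We do not assume its value: Proposition~\ref{sign} shows that $\varepsilon=1$.

\begin{rem}\label{status}
{\rm The count and its deformation invariance are constructed in \cite{ES1,ES2}, with orientations as in \cite{Pk}. Property (A4) is its definition in the absence of multiple covers. Property (A5) describes how orientations and linking numbers depend on choices (\cite[Chapter 8]{FOOO}, \cite[Section 2]{ES1}), and (A6) is proved in \cite{ES3}.

Those papers state their theorems for a fixed ambient manifold. We use (A3) on open subsets with compact moduli spaces, together with (A1) and (A2). These express that the perturbations can be made in an arbitrarily small neighborhood of the unperturbed moduli space, and independently on disjoint parts of the target. They are the bordered form of the locality of the virtual class used in \cite{IP}. We know no reference that isolates them as theorems for the construction of \cite{ES2}, which is why we list them as hypotheses.}
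\end{rem}

\section{Links of Discs}

\subsection{Definition}

Let $H$ be a spin $3$-manifold. A framed knot $K$ gives a loop in the frame bundle. Put $\sigma(K)=1$ if it lifts to a loop in the spin bundle, and $\sigma(K)=-1$ otherwise. A twist reverses $\sigma$. In an integral homology sphere $\sigma(K)=(-1)^{f+1}$, where $f$ is the self-linking number.

Let $\Gamma$ be an abelian group with homomorphisms $\omega:\Gamma\to\R$ and $\pa:\Gamma\to H_1(H)$.

\begin{df}
A \emph{link of discs} $\ell$ is a finite framed link in $H$ whose components $K_i$ carry labels $\beta_i\in\Gamma$, $k_i\in\Z$, $e_i=\pm1$, with $\omega(\beta_i)>0$ and $\pa\beta_i=[K_i]$. Its \emph{series} $\bra\ell\ket$ is obtained by placing $\Psi(\sigma(K_i)a^{k_i}T^{\beta_i})^{e_i}$ along each $K_i$.
\end{df}

By the Cauchy and hook formulas,
\begin{equation}\label{hook}
\Psi(\pm x)^{\pm1}=\sum_\lambda\frac{q^{\mp\kappa_\lambda/4}}{\prod_{\square\in\lambda}\{h(\square)\}}W_\lambda\,x^{|\lambda|}.
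\end{equation}
So a positive twist takes $\Psi(x)$ to $\Psi(-ax)^{-1}$. Since it also reverses $\sigma$, \emph{each $e_i$ can be given either value} by changing the framing and $k_i$.

\subsection{The pentagon relation}

Let $\alpha_1,\alpha_2$ be simple curves on a punctured torus which meet once, such that the product $\alpha_1\alpha_2$ has a positive crossing. Let $\alpha_{12}$ be their oriented smoothing. The pentagon relation (\cite{Hu}; see also \cite[Theorem 5.1]{Na}) is the identity
\begin{equation}\label{pentagon}
\Psi_{\alpha_1}(x)\,\Psi_{\alpha_2}(y)=\Psi_{\alpha_2}(y)\,\Psi_{\alpha_{12}}(xy)\,\Psi_{\alpha_1}(x)
\end{equation}
in the skein algebra of the punctured torus. We have $\sigma(\alpha_{12})=\sigma(\alpha_1)\sigma(\alpha_2)$. This is clear for the translation invariant spin structure, and hence holds for all.

\begin{lm}\label{cross}
A crossing between two different components of a link of discs, with classes $\beta_1,\beta_2$, can be changed without changing the series, at the cost of adding one component of class $\beta_1+\beta_2$.
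\end{lm}

\paragraph{Proof.}
A neighborhood of the two components and the short arc joining them at the crossing is a thickened punctured torus. We may choose the identification so that both have the surface framing. For a positive crossing, arrange $e_1=e_2=1$ and use (\ref{pentagon}). For a negative crossing, arrange $e_1=e_2=-1$ and use the inverse of (\ref{pentagon}). $\Box$

\medskip

Now let $G$ be an open handlebody, viewed as a thickened surface. Let $\Gamma=\Z$, call the label of a component its \emph{degree}, and work modulo $T^{n+1}$.

\begin{lm}\label{group}
The series of links of discs in $G$ form a multiplicative group.
\end{lm}

\paragraph{Proof.}
They are closed under stacking. Let $K$ be a component of $\ell$, and choose a diagram. Wherever $K$ passes under another component $K'$, change the crossing by Lemma~\ref{cross}. This removes one such crossing and creates finitely many with a component of degree greater than $\deg K'$. Components of degree greater than $n$ may be deleted, so the process ends. We get $\bra\ell\ket=\bra K\ket\bra\ell'\ket$, where $\ell'$ consists of the other components of $\ell$ and of components of degree greater than $\deg K$.

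Repeating this with $\ell'$ is again a finite process, so every series is a product of series $\bra K\ket$ of knots. Finally let $\ell$ consist of $K$ and a parallel copy with the opposite exponent. Then $1=\bra\ell\ket=\bra K\ket\bra\ell'\ket$, which inverts $\bra K\ket$. $\Box$

\medskip

Consequently
\[
\Lambda(G)=\{\delta\in\Sk(G)\mid 1+\delta T^n\text{ is the series of a link of discs}\}
\]
is an additive group. The substitutions $T\mapsto a^{\pm1}T$ show that $a^n\Lambda(G)=\Lambda(G)$.

\subsection{Abelian evaluation}

\begin{lm}\label{ks}
If $\ell$ is a link of discs in an integral homology sphere, then every coefficient of $\Log\,\ev\bra\ell\ket$ lies in $z^{-1}\Z[q^{\pm1/2}]$.
\end{lm}

\paragraph{Proof.}
Arrange that all $e_i=1$, and let $(l_{ii'})$ be the linking matrix. Under $\ev$ each braid generator acts by $q^{1/2}$. Hence $W_\lambda$ gives zero unless $\lambda=(d)$, and $W_{(d)}$ gives the same value as $d$ parallel strands. By (\ref{hook}),
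\[
\ev\bra\ell\ket=\sum_{d_1,\dots,d_r\ge0}(-q^{1/2})^{\sum l_{ii'}d_id_{i'}}\prod_i\frac{y_i^{d_i}}{(1-q)\cdots(1-q^{d_i})},
\]
where $y_i=q^{(k_i+1)/2}T^{\beta_i}$. For every symmetric integer matrix $(l_{ii'})$, the $\Log$ of this series in the $y_i$ has coefficients in $(1-q)^{-1}\Z[q^{\pm1/2}]$, by \cite[Section 6.1, Theorem 9]{KS}. $\Box$

\section{Moduli of Simple Curves}

\subsection{Compactness}

Call a compatible $J$ \emph{reflexive} if a tubular neighborhood $N$ of $L$ has an antisymplectic, antiholomorphic involution $\iota$ with fixed locus $L$. From now on all $J$ are reflexive, and $(N,\iota)$ is fixed in families. The form $\omega$ is exact relative to $L$ on $N$. So, after shrinking $N$, no nonconstant holomorphic map has image in $\overline N$.

A \emph{curve} is a $J$-holomorphic map $(\Sigma,\pa\Sigma)\to(X,L)$, with $\Sigma$ compact and connected, whose restriction to the interior is injective and avoids $L$ outside a finite set. We identify it with its current of integration. It is \emph{embedded} if it is an embedding that meets $L$ only along $\pa\Sigma$. An immersed curve has a normal Cauchy--Riemann operator $D$ of index zero, and it is \emph{regular} if $D$ is invertible.

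\begin{lm}\label{compact}
Let $J_\nu\to J$ smoothly, and let $C_\nu$ be $J_\nu$-curves of bounded area in a compact set. A subsequence converges, as currents and in Hausdorff distance, to a finite sum $\sum m_iC_i$ of $J$-curves with $m_i>0$. The convergence is smooth near every point where the limit is embedded with multiplicity one.
\end{lm}

\paragraph{Proof.}
We use two local facts about closed integral $2$-currents with positively oriented complex tangent planes (\cite{RT}; \cite[Lemma 1.9]{DW} and its proof). First, a sequence of bounded mass subconverges, together with the supports, to such a current. Second, such a current is locally a finite sum of simple holomorphic discs with positive multiplicities.

Apply these to $C_\nu$ in $X\setminus L$, and to the doubles $(C_\nu\cap N)-\iota_*(C_\nu\cap N)$, which are closed in $N$. Call the limits $S$ and $\hat S$. The totally real submanifold $L$ meets $\hat S$ in a set of measure zero. So no area is lost along $L$, and $\hat S=S-\iota_*S$.

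The involution lifts to the normalization of the support of $\hat S$. The preimage of $L$ there consists of the fixed $1$-manifold and a discrete set. The multiplicity of $S$ is constant on each component of the complement of the fixed $1$-manifold. Cutting along it presents $S$ as a finite sum of curves. The last assertion is Allard's theorem \cite{Al} for the minimal surfaces $C_\nu$ and their doubles. $\Box$

\medskip

The same argument writes the current of any holomorphic map as a sum of curves. So the conditions on maps in Section~\ref{axioms} can be checked on curves.

\subsection{Transversality}

Call $J$ \emph{generic} if its curves are regular, embedded and pairwise disjoint. Call $J$ \emph{discrete} if it has only countably many curves. Generic structures are discrete.

We will use the following standard observation (compare \cite[Section 6]{We}). Near an injective immersed point of a curve $C$ outside $\overline N$, the component of a variation of $J$ that maps tangent to normal directions can be any antilinear map, depending arbitrarily on the position. Hence:
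\begin{itemize}
\item[$(*)$] A variation of $J$ can add to the Cauchy--Riemann equation for the graph of a normal section $\xi$ any term which is supported near this point and is a homogeneous polynomial of degree $0$, $1$ or $2$ in $\xi$. The terms of lower degree are unchanged.
\end{itemize}
Suppose that $D$ has corank $c>0$, and fix $0\ne\eta\in\ker D^*$. By unique continuation, the map $B\mapsto\bra B\,\cdot\,,\eta\ket$ from the linear terms in $(*)$ to $(\ker D)^*$ is onto. So in the universal moduli space the locus of corank $c$ lies locally in a submanifold of codimension $c$.

\begin{lm}\label{generic}
\begin{enumerate}
\item Any $J$ can be made generic by a small perturbation outside $\overline N$.
\item Let $J_t$, $t\in[0,1]$, be a path and $C_t$ a smooth family of finite unions of $J_t$-curves. A small perturbation outside $\overline N$, vanishing to infinite order along $C_t$, makes every $J_t$ discrete. Endpoints which are already discrete may be kept fixed.
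\end{enumerate}
\end{lm}

\paragraph{Proof.}
Every curve, other than the components of $C_t$ in (2), has an open set of injective points in the region where $J$ may vary. For two distinct curves these sets may be taken disjoint. So the universal moduli spaces of curves and of pairs of curves are Banach manifolds. The evaluation maps at distinct points, and the evaluation of the derivative, are submersions (see \cite[Section 3.4]{MS}, \cite{OZ}, \cite{ES1}).

Interior and boundary double points have codimension $2$ and $1$. Interior points on $L$ have codimension $1$. Interior and boundary critical points have codimension $4$ and $2$. The index is zero and there are countably many topological types, so the Sard--Smale theorem gives (1). It also shows that along a generic path in (2) all the other curves are immersed.

Two distinct curves can be perturbed independently. So the condition that both fail to be regular at the same $t$ lies in a countable union of submanifolds of codimension $2$, and a generic path avoids it. At each $t$, then, all but finitely many curves are regular. Regular curves are isolated in a second countable space, so there are countably many. $\Box$

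\medskip

For generic $J$, a limit of curves as in Lemma~\ref{compact} has connected support, so it is $mC$ for a single curve $C$. If the curves in the sequence are distinct then $m\ge2$, because $C$ is regular.

\subsection{Isolating neighborhoods}\label{isolate}

A relatively compact open set $U$ is \emph{isolating} if every curve of area at most $E$ in $\overline U$ lies in $U$. By Lemma~\ref{compact} this condition is open in $J$, and $U$ is an $E$-proper target uniformly for nearby structures. By (A3), $Z(U)$ is then unchanged by small perturbations. In an $E$-proper target, any relatively compact open set containing all the curves is isolating. So we may always make $J$ generic.

If $J$ is discrete and $C$ is compact, the set $\{\dist(\cdot,C)<r\}$ is isolating for all but countably many small $r$. It suffices that $r$ is not the maximum of $\dist(\cdot,C)$ on any curve.

Let $C$ be an embedded bordered curve. A \emph{tube} about $C$ is a set of this form whose closure lies in a tubular neighborhood $V$ of $C$. Since $H_2(V)=0$ and $H_2(V,L\cap V)=\Z[C]$, each curve in a tube is bordered and has class $d[C]$ with $d\ge1$. We call $d$ its \emph{degree}. Suppose that $C$ is regular and the tube is small. By Lemma~\ref{compact} and the implicit function theorem, for every structure near $J$ the closed tube contains exactly one curve of degree one. This curve is regular, embedded and close to $C$.

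\subsection{Local models}

\begin{lm}\label{normal}
Let $C$ and $C'$ be embedded bordered curves in two targets, with the same area and topological type. Fix framings of their boundaries and a bijection between their boundary components. Then there is a symplectomorphism between neighborhoods of $C$ and $C'$ which matches the curves, the oriented Lagrangians, the involutions and these data. Under it, the two almost complex structures are joined by a reflexive path for which $C$ stays holomorphic.
\end{lm}

\paragraph{Proof.}
Extend both curves across the boundary by reflection. Choose an area preserving diffeomorphism between them which induces the given bijection and is equivariant near the boundary. Since $c_1(X,L)=0$, both symplectic normal bundles have Chern number $-\chi$ relative to the framings. So the diffeomorphism lifts to a bundle isomorphism which preserves the framings and is equivariant near the boundary.

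Apply the proof of the symplectic neighborhood theorem with $\iota$-invariant metrics. The resulting symplectomorphism is equivariant near the boundary, so it preserves the Lagrangians. For the path, interpolate linearly between the two metrics and apply the polar decomposition. This respects $\iota$ and the splitting of $TX|_C$ into tangent and normal parts. $\Box$

\begin{lm}\label{hl}
In {\rm(A6)}, the disc $D$ is regular and is the only curve. After a change of K\"ahler form near $D$ that does not affect $Z$, the complex structure is reflexive.
\end{lm}

\paragraph{Proof.}
On a holomorphic map, $w_1w_2w_3$ has real boundary values, so it is constant. If it is nonzero, Stokes' theorem shows that the area is $\pi$ times the total boundary winding number of the nowhere vanishing function $w_1$, which is zero. If it is zero, then $w_2=w_3=0$ on the boundary, hence everywhere. An element of the kernel of the normal operator is a pair of holomorphic functions with $w_1\xi_3=\bar\xi_2$ on $\pa D$. Both sides are then constant, and so both vanish.

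Since $L$ is real analytic, it has a local antiholomorphic reflection $\iota$, and $\omega=dd^c\varphi$ near $L$ with $\varphi=O(\dist(\cdot,L)^2)$. Then $\varphi\circ\iota-\varphi=O(\dist(\cdot,L)^3)$. Cut off $\frac12(\varphi\circ\iota-\varphi)$ at distance $\rho$ from $L$ and add $dd^c$ of the result to $\omega$. Near $D$ this changes $\omega$ by $O(\rho)$, keeps its relative class, and makes $\iota$ antisymplectic near $L$. Now use (A1) and (A3). $\Box$

\medskip

The last model describes a boundary crossing. Let $\Sigma$ be a connected bordered surface with two distinct boundary points $p_1,p_2$, or else two discs with one such point on each. Give each component area $A$. Let $\Sigma_0$ be the oriented surface obtained by attaching a band at $p_1,p_2$.

Extend $\Sigma$ by an open collar. Take a $\C^2$-bundle over it, trivialized near $\pa\Sigma$, of relative Chern number $-\chi$ on each component. A thin neighborhood of the zero section has a symplectic form and a compatible $J_0$ making $\Sigma$ holomorphic, both standard over a collar of $\pa\Sigma$. The Lagrangian is $\pa\Sigma\times\R^2$, and $N$ is the part over that collar. By $(*)$ we may assume that $\Sigma$ is regular.

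Use standard coordinates $(w_1,w_2,w_3)$ at $p_1$ and at $p_2$, with $w_1$ along $\Sigma$ and with fibers $|w_2|,|w_3|<\rho$. Identify the two polydiscs of radius $\rho$ by $(w_1,w_2,w_3)\mapsto(w_2,w_1,-w_3)$. This gives a pair $(X_*,L_*)$ which retracts onto $(C_*,\pa C_*)$, where $C_*$ is the image of $\Sigma$ and has one boundary node. With any spin structure and bounding chain, it is a target. By Lemma~\ref{generic} we may assume that $J_0$ is discrete.

Let $b(w_1)=b(\bar w_1)$ be a cutoff function at $p_1$, supported in the collar and equal to $1$ for $|w_1|\le2\rho$. The flow of the Hamiltonian $b(w_1)\,\mathrm{Im}\,w_3$ commutes with $\iota$, and near the node it is a real translation. Pushing $J_0$ forward along the first branch gives reflexive structures $J_t$, all standard near the node. They have regular curves $\Sigma\to X_*$ whose boundaries pass from a negative crossing $K_-$ to a positive crossing $K_+$ at $t=0$. Let $K_0\subset L_*$ be the oriented smoothing, and frame the three links compatibly.

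\begin{lm}\label{node}
Let $U$ be a sufficiently small isolating neighborhood of $C_*$ for $J_0$. Let $t>0$ be small, and let $J_\pm$ be small generic perturbations of $J_{\pm t}$. Let $\mathcal B_\pm$ be the set of $J_\pm$-curves in $U$ of class $[C_*]$, other than the deformation of $\Sigma$. Each $C\in\mathcal B_\pm$ has the type of $\Sigma_0$ and has boundary isotopic to $K_0$. Moreover, for some integer $m$,
\begin{equation}\label{wall}
\sum_{C\in\mathcal B_-}s(C)a^{k(C)}-\sum_{C\in\mathcal B_+}s(C)a^{k(C)}=\pm a^m .
\end{equation}
\end{lm}

\paragraph{Proof.}
By Lemma~\ref{compact}, a curve $C\subset U$ of class $[C_*]$ is close to $C_*$ as a current, and smoothly close away from the node. Put $u=w_1+w_2$ and $v=w_1-w_2$. Near the node, the double of $C$ is a complex curve of degree two over a small $u$-disc. Over an outer annulus it consists of two graphs close to $v=\pm u$, $w_3=0$. By the maximum principle, $C$ is the part over $\mathrm{Im}\,u\ge0$. Let $v_1,v_2$ be the two values of $v$. The function $(v_1-v_2)^2$ is holomorphic, real on the real axis, and close to $4u^2$ on the annulus. So it has two zeros.

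If both zeros are real, the covering is unbranched over the upper half disc. Then $C$ consists there of two graphs, which continue the two branches. So $C$ is close to $\Sigma$ as a map, and by regularity it is the deformation of $\Sigma$.

Otherwise there is one simple zero in the upper half disc and none on the real axis. The covering has one branch point, so $C$ has the type of $\Sigma_0$. Its two boundary arcs are graphs over the real $u$-axis with $v_1\ne v_2$, so they form the smoothing $K_0$.

The coefficient of $T^{[C_*]}$ in $Z(U)$ is the same for $J_+$ and $J_-$. By (A4), together with (A1) and (A2) in the case of two discs, it equals
\[
s\,a^mz^{-\chi(\Sigma)}K_\pm+\sum_{C\in\mathcal B_\pm}s(C)a^{k(C)}z^{1-\chi(\Sigma)}K_0,
\]
with the same sign $s$ and integer $m$ on both sides. Now use $K_+-K_-=zK_0$ and the fact that $L_*$ embeds in $\R^3$. $\Box$

\section{Construction of the Link of Discs}

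\subsection{The induction}

We prove the following statement for every $n\ge1$.

\medskip
\noindent$\mathbf P(n)$. \emph{Let $J$ be generic and $E$-proper on a target $(X,L)$. Suppose that every curve of area at most $E$ is bordered and has area greater than $E/(n+1)$. Let $j:L\to H$ be a spin embedding with $H$ connected. Then $j_*Z=\bra\ell\ket$ for a link of discs $\ell$ in $H$ whose classes have area greater than $E/(n+1)$.}
\medskip

\paragraph{Proof of $\mathbf P(1)$.}
Here (A4) applies, and products of two terms have area greater than $E$. The linear term of a disc can be any $\pm a^kz^{-1}K\,T^\beta$ with $K$ a knot in the class $j_*\pa\beta$. So it suffices to write $z^{2g+h-1}$ times a link with $h\ge1$ components as an integer combination of homologous knots.

Since $H$ is connected, any two strands can be brought together. The relation $zK_0=K_+-K_-$ then trades a factor $z$ for a difference of two links. These have one component fewer if the strands lie on different components, and one more otherwise. Merge $h-1$ times, then split and merge $g$ times. $\Box$

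\subsection{The obstruction}

Fix $n\ge2$ and assume $\mathbf P(n-1)$.

A \emph{local pair} is a target $U$ with an $nA$-proper $J$ and a spin embedding $j$ of its Lagrangian into a handlebody $G$, subject to two conditions. First, $\omega$ vanishes on $H_2(U)$. Second, there is $\gamma\in H_1(G)$ such that each class $\beta$ has $\omega(\beta)=dA$ and $j_*\pa\beta=d\gamma$ for an integer $d$, its \emph{degree}. Isolating tubes are examples. We write $T^d$ for $T^\beta$.

Making $J$ generic and applying $\mathbf P(n-1)$ with the bound $(n-1)A$, we get
\[
j_*Z(U)=\bra\ell\ket+\delta\,T^n \pmod{T^{n+1}}.
\]
By Lemma~\ref{group}, the class
\[
o(U)=[\delta]\in\Sk(G)/\Lambda(G)
\]
does not depend on $\ell$. It is determined by $j_*Z(U)$, so it is deformation invariant.

\begin{lm}\label{linear}
Under the hypotheses of $\mathbf P(n)$, there are finitely many curves $C_1,\dots,C_r$ of area at most $E/n$. Let $G_i\subset H$ be handlebodies, and let $U_i$ be disjoint isolating tubes about the $C_i$ with $j(L\cap U_i)\subset G_i$. Then
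\[
j_*Z=\bra\ell\ket+\sum_i\delta_i\,T^{n[C_i]},
\]
where $\delta_i\in\Sk(G_i)$ represents $o(U_i)$, and the classes of $\ell$ have area greater than $E/(n+1)$.
\end{lm}

\paragraph{Proof.}
Infinitely many such curves would accumulate at some $mC$ with $m\ge2$. The area of $C$ would be at most $E/2n\le E/(n+1)$, which is excluded.

Divide the curves of area at most $E$ into families. The $i$-th family consists of those contained in $U_i$, and the $0$-th of all the others. Let $S_i$ be the union of the $i$-th family. Each $S_i$ is compact by Lemma~\ref{compact}, because the tubes are isolating. The $S_i$ are disjoint because $J$ is generic. By (A1) and (A2),
\[
j_*Z=Z_0\sqcup Z_1\sqcup\dots\sqcup Z_r,
\]
where $Z_i$ is the count of any small neighborhood of $S_i$. Thus $Z_i$ is defined compatibly in all neighborhoods of $F_i=j(S_i\cap L)$.

The set $F_0$ may run through the tubes and link the other $F_i$. We therefore replace one factor at a time, working in the complement of the others. This is legitimate for two reasons. Each $F_i$ is a compact countable union of smooth circles, so by general position its removal does not disconnect a $3$-manifold. Also, modulo any power of $z$, an identity in the complement of $F_i$ uses finitely many skein relations, and so it holds outside some neighborhood of $F_i$.

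The curves of the $0$-th family have area greater than $E/n$. By $\mathbf P(n-1)$ we have $Z_0=\bra\ell_0\ket$ in $H\setminus(F_1\cup\dots\cup F_r)$. For $i=1,\dots,r$ in turn, apply $\mathbf P(n-1)$ to the $i$-th family, with the bound $(n-1)\,\omega(C_i)$, in the connected manifold
\[
G_i\setminus(\ell_0\cup\dots\cup\ell_{i-1}\cup F_{i+1}\cup\dots\cup F_r).
\]
Since $(n+1)\,\omega(C_i)>E$, this gives $Z_i=\bra\ell_i\ket+\delta_iT^{n[C_i]}$, and $\delta_i$ represents $o(U_i)$. Every nonconstant term of the other factors has area greater than $E/(n+1)$, so its union with $\delta_iT^{n[C_i]}$ is discarded. Take $\ell=\ell_0\cup\dots\cup\ell_r$. $\Box$

\medskip

Let $C$ be a regular embedded bordered curve for a discrete $J$. Let $j$ be a spin embedding of a neighborhood of $\pa C$ in $L$ into a handlebody $G$. Define $o(C)=o(U)$, where $U$ is a small isolating tube about $C$.

This does not depend on $U$. Given two tubes, perturb $J$ to a generic structure. Both tubes stay isolating and contain the same single curve of degree one. Lemma~\ref{linear} identifies both obstructions with that of a still smaller tube.

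By Section~\ref{isolate}, $o(C)$ is unchanged when $J$ is replaced by a nearby discrete structure. Hence Lemma~\ref{linear} gives
\begin{equation}\label{additive}
o(U)=\sum_{\deg C=1}o(C)
\end{equation}
for every local pair with discrete $J$ whose curves of degree one are regular and embedded.

\subsection{Deformation of the curve}

\begin{pro}\label{invariance}
Let $K=j(\pa C)$, with any framing. The element
\[
s(C)\,a^{-nk(C)}\,o(C)\in\Sk(G)/\Lambda(G)
\]
depends only on the genus of $C$ and the isotopy class of the framed link $K\subset G$.
\end{pro}

\paragraph{Proof.}
\emph{Step 1.} The element is constant along any path $(C_t,J_t)$ of regular embedded curves with discrete endpoints. Indeed, by Lemma~\ref{generic} we may make every $J_t$ discrete, and then $o$, $s$ and $k$ are locally constant.

\emph{Step 2.} Take two curves with the same genus and the same $K$. Rescale so that their areas agree, and identify neighborhoods by Lemma~\ref{normal}. The two embeddings into $G$ become isotopic, so the spin structures agree. By (A5), a change of bounding chain replaces $T$ by $a^cT$. This adds $c$ to $k$ and multiplies $o$ by $a^{nc}$, so it has no effect on the element. We may thus assume that there is one target, one curve $C$, and a path $J_t$ making $C$ holomorphic.

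By $(*)$ and Sard's theorem, we may assume that the normal operator $D_t$ is invertible except at finitely many times $t_0$. At each of them, $\ker D_{t_0}=\R\xi$, $\ker D_{t_0}^*=\R\eta$ and $\bra\dot D_{t_0}\xi,\eta\ket\ne0$. It remains to cross one such time.

\emph{Step 3.} Extend the path to a family $J_{t,\mu}$ with $J_{t,0}=J_t$. By Lyapunov--Schmidt reduction, the curves smoothly close to $C$ are the zeros of a smooth real function $F(t,x,\mu)$, where $x$ is the coordinate along $\xi$. A zero is a regular curve exactly when $F_x\neq0$. We have $F(t,0,0)=0$, and at $(t_0,0,0)$ we have $F_x=0$ and $F_{tx}\ne0$. A quadratic term in $(*)$ makes $F_{xx}\ne0$ there. By Lemma~\ref{generic} we make all $J_t$ discrete without affecting these conditions. A constant term in $(*)$ lets us choose the extension with $F_\mu\ne0$.

Let $U$ be a small isolating tube for $J_{t_0}$. By Lemma~\ref{compact}, for $(t,\mu)$ near $(t_0,0)$ its curves of degree one are exactly the small zeros of $F$. For $t=t_0$ and one sign of $\mu$ there are none, and this persists under a small generic perturbation. Hence $o(U)=0$, and the linear term of $Z(U)$ vanishes.

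For $\mu=0$ and $t$ slightly less than $t_0$ there are two zeros, $C$ and another curve $C'$, with opposite signs of $F_x$. By (\ref{additive}) and (A4),
\[
o(C')=-o(C),\qquad s(C')=-s(C),\qquad k(C')=k(C).
\]
So $C$ and $C'$ give the same element. Near $(t_0,0,0)$ the set $F=0$ is a graph over the $(t,x)$-plane, and the smooth arc $F_x=0$ divides it into two connected halves. The pair $(C',J_t)$ lies in the same half as $(C,J_{t'})$ for $t'$ slightly greater than $t_0$. Step 1 completes the proof. $\Box$

\subsection{Multiple covers of the disc}

\begin{pro}\label{sign}
In {\rm(A6)} we have $\varepsilon=1$.
\end{pro}

\paragraph{Proof.}
Suppose that $\varepsilon=-1$. We use the obstruction with $n=2$, which needs only $\mathbf P(1)$. We have
\[
\Psi(-x)=\Psi(x)^{-1}\big(1-P_2x^2/\{2\}\big)\pmod{x^3}.
\]
By Lemma~\ref{hl} and Proposition~\ref{invariance}, every regular embedded disc $C$ with framed boundary $K$ therefore has
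\begin{equation}\label{wrong}
o(C)=s(C)\,a^{2k(C)}\sigma(K)\,P_2(K)/\{2\}.
\end{equation}
Let $G$ be a solid torus about $K$. The series $Y=\Psi(-\sigma(K)a^{k(C)}T)^{-s(C)\sigma(K)}$ has the same linear term and the same obstruction as a small isolating tube $U$ about $C$. So $Z(U)=Y(1+\delta T^2)$ modulo $T^3$, with $\delta\in\Lambda(G)$. Let $\theta$ be the substitution $T\mapsto-T$. Then $\theta Z(U)$ is, modulo $T^3$, the series of a link of discs in $G$.

Now take the model of Lemma~\ref{node} with two discs. Embed $L_*$ in $S^3$ and give it the induced spin structure. Let $T_1,T_2$ correspond to the two discs, let $\theta$ change the sign of both, put $E=4A$, and work modulo $T_1^3$ and $T_2^3$. For either of $J_\pm$, write $Z=Z_0\sqcup Z_1\sqcup Z_2$ as in the proof of Lemma~\ref{linear}, using small isolating tubes about the two discs.

The curves of the $0$-th family have area at least $2A$. Apply Lemma~\ref{linear} to this family in $S^3\setminus(F_1\cup F_2)$. It gives
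\[
Z_0=\bra\ell_0\ket+\sum_{C\in\mathcal B_\pm}\delta_C\,T_1^2T_2^2,
\]
where $\delta_C$ represents $o(C)$. The components of $\ell_0$ of odd total degree have degree $3$ and enter only linearly. So $\theta\bra\ell_0\ket$ is again the series of a link of discs.

For $i=1,2$, the series $\theta Z_i$ is the series of a link of discs in any connected open set containing $F_i$. To see this, choose a smaller isolating tube about the disc, whose Lagrangian lies in a solid torus in that set. Modulo $T_i^3$, the series $Z_i$ is the count of the smaller tube plus terms from curves of degree two. The first part was treated above, and the second is covered by $\mathbf P(1)$.

Replacing one factor at a time, we obtain
\[
\theta Z=\bra\ell_\pm\ket+\sum_{C\in\mathcal B_\pm}\delta_C\,T_1^2T_2^2 .
\]
The left side is the same for $J_+$ and $J_-$. By Lemma~\ref{ks}, the two sums of the $\ev(\delta_C)$ agree modulo $z^{-1}\Z[q^{\pm1/2}]$. The same lemma shows that $\ev\,\Lambda(G)\subset z^{-1}\Z[q^{\pm1/2}]$ for any handlebody $G\subset S^3$. The curves in $\mathcal B_\pm$ are discs, so (\ref{wrong}) applies to them. Since $\ev\,P_2(K_0)$ is a power of $q$, equation (\ref{wall}) with $a$ replaced by $a^2$ gives $1/\{2\}\in z^{-1}\Z[q^{\pm1/2}]$. This is false. $\Box$

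\subsection{Vanishing of the obstruction}

We return to general $n$, still assuming $\mathbf P(n-1)$.

\begin{pro}\label{vanish}
$o(C)=0$ for every $C$, $G$ and $j$.
\end{pro}

\paragraph{Proof.}
Let $C$ have genus $g$ and $h$ boundary components. Let $\bar o$ be the element of Proposition~\ref{invariance} for $K=j(\pa C)$. We induct on $2g+h$.

If $C$ is a disc, embed the solid torus of (A6) in $G$ as a neighborhood of $K$, with the induced spin structure. By Proposition~\ref{sign} its count is the series of a single disc. By Lemma~\ref{hl} and Proposition~\ref{invariance}, $\bar o=0$.

Otherwise $C$ has the type of $\Sigma_0$ for a connected $\Sigma$ with smaller $2g+h$. If $h\ge2$, take $\Sigma$ of type $(g,h-1)$ with $p_1,p_2$ on one boundary circle. If $h=1$, take $\Sigma$ of type $(g-1,2)$ with $p_1,p_2$ on different circles. The manifold $L_*$ is a regular neighborhood of the union of $K_0$ and an arc. Since $G$ is connected, there is an orientation preserving embedding $L_*\to G$ taking $K_0$ to $K$ as framed links. Give $L_*$ the induced spin structure.

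The neighborhood $U$ of Lemma~\ref{node} is now a local pair. The deformation of $\Sigma$ has zero obstruction by induction. So for each of $J_\pm$, equation (\ref{additive}) and Proposition~\ref{invariance} give
\[
o(U)=\sum_{C'\in\mathcal B_\pm}s(C')\,a^{nk(C')}\,\bar o .
\]
Subtract, and use (\ref{wall}) with $a$ replaced by $a^n$. We get $\pm a^{nm}\bar o=0$, so $\bar o=0$. $\Box$

\medskip

\paragraph{Proof of $\mathbf P(n)$.}
Since $H$ is connected, each $j(\pa C_i)$ lies in a handlebody $G_i\subset H$. Apply Lemma~\ref{linear}. By Proposition~\ref{vanish}, $1+\delta_iT^{n[C_i]}$ is the series of a link of discs $\ell_i'$ in $G_i$. Shrink each $G_i$ by an isotopy into a thin neighborhood of a spine. In general position these neighborhoods are disjoint from each other and from $\ell$. Then $j_*Z=\bra\ell\cup\ell'_1\cup\dots\cup\ell'_r\ket$. $\Box$

\medskip

\paragraph{\bf Proof of Theorem~\ref{main}.}
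Make $J$ generic. A limit of bordered curves meets $L$, and a limit of closed curves has no boundary. So the unions of the closed and of the bordered curves of area at most $E$ are disjoint compact sets, and the first is disjoint from $L$. By (A1) and (A2), $Z=Z^{\rm cl}Z^{\rm op}$, where $Z^{\rm op}$ is the count of a neighborhood of the second set. By Lemma~\ref{compact} the areas of curves have a positive lower bound, so $\mathbf P(n)$ applies for large $n$. Finally, arrange that all $e_i=1$. $\Box$

\section{Integrality}

\subsection{Homology spheres}

\paragraph{\bf Proof of Theorem~\ref{ov}.}
Integrality and finiteness follow from Theorem~\ref{main} and Lemma~\ref{ks}. Since $Z$ is invariant, a deformation multiplies $Z^{\rm op}$ by a series involving only classes with $\pa\beta=0$. The $\Log$ of this factor involves only such classes. $\Box$

\subsection{Solid tori}

The links in the solid torus span a polynomial algebra in the $P_d$, $d\ne0$, over $\Q(q^{1/2})[a^{\pm1}]$. The complete symmetric function $h_d[z\bx_+]$ is $z$ times the closure of the product of the standard generators of the braid group on $d$ strands \cite{MoS}. Turaev's reduction \cite{Tu} of links to products of these closures and their reverses uses only crossing changes. It therefore shows that $z^c$ times a link with $c$ components is a $\Z[z^2,a^{\pm1}]$-combination of the $s_\lambda[z\bx_+]s_\mu[z\bx_-]$.

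Call a series in several alphabets \emph{integral} if its coefficients with respect to the products of the $s_\lambda[z\bx]$ lie in $\Z[q^{\pm1/2},a^{\pm1}]$. Call a series $Y$ \emph{admissible} if $z^2\Log\,Y$ is integral. We use two theorems.
\begin{enumerate}
\item[(i)] (Liu--Peng--Zhu \cite{LPZ}.) For a link in $S^3$ with framings $f_i$, decorate the $i$-th component by $\sum_\lambda(-1)^{f_i|\lambda|}s_\lambda[\bx_i]W_\lambda$. The HOMFLYPT evaluation is admissible.
\item[(ii)] (Mellit \cite{Me}, with $t=q^{-1}$.) The Hall pairing of two admissible series in a common alphabet is admissible, provided it converges in the remaining formal variables.
\end{enumerate}

\paragraph{\bf Proof of Theorem~\ref{lmov}.}
By Theorem~\ref{main} it suffices to treat $\bra\ell\ket$ for a link of discs in the solid torus. Give each disc its own variable $x_i$ in place of $a^{k_i}T^{\beta_i}$. We show that $\bra\ell\ket$ is admissible.

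Embed the solid torus in $S^3$ in the standard way. Add two parallel $0$-framed meridians with opposite orientations, decorated as in (i) with alphabets $\by_\pm$. For an element $F$ of the skein of the solid torus, let $\Phi(F)$ be the resulting evaluation, divided by its value at $F=1$. A disc is the specialization $z\bx_i=-e_ix_i$ of the decoration in (i), so $\Phi\bra\ell\ket$ is admissible. By (i) for two oppositely oriented cores and the two meridians, and by (ii), $\Phi$ takes admissible series to admissible series. Taking linear terms, it takes integral elements to integral series.

We claim that, conversely, \emph{$F$ is integral if $\Phi(F)$ is}. Grant this, and suppose that $z^2\Log\bra\ell\ket$ is integral below some total degree in the $x_i$. Let $F$ be its part in that degree. To this order $\bra\ell\ket=Y+F/z^2$ with $Y$ admissible, and so
\[
z^2\Log\,\Phi\bra\ell\ket=z^2\Log\,\Phi(Y)+\Phi(F).
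\]
Hence $\Phi(F)$ is integral, and so is $F$. By induction $\bra\ell\ket$ is admissible.

To prove the claim, use the basis $W_{\lambda,\mu}$ of \cite{HM}. It equals $s_\lambda[\bx_+]s_\mu[\bx_-]$ plus an integer combination of such products of lower degree. Put $B_\lambda=\sum_{\square\in\lambda}q^{c(\square)}$, where $c$ is the content, and let a bar denote $q\mapsto q^{-1}$. The eigenvalues of the meridians on this basis \cite{MoS} give
\[
\Phi(W_{\lambda,\mu})=u_{\lambda,\mu}\,\Exp\big(z\by_+(aB_\lambda-a^{-1}\bar B_\mu)+z\by_-(aB_\mu-a^{-1}\bar B_\lambda)\big),
\]
where $u_{\lambda,\mu}$ is the value of $W_{\lambda,\mu}$ at $\bx_\pm=(a-a^{-1})/z$.

Give $a$ weight $1$ and $P_{\pm d}$ weight $d$, and let $F'$ be the part of $F$ of top weight $w$. After $\by_\pm\mapsto\by_\pm/a$, the coefficient of $a^w$ in $\Phi(F)$ is $(S\otimes S)(F'|_{a=1})$, where
\[
S(s_\lambda)=s_\lambda[1/z]\,\Exp(z\by B_\lambda).
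\]
In particular $S$ preserves integrality. Let $\tau s_\lambda=(-1)^{|\lambda|}q^{\kappa_\lambda/2}s_\lambda$. The skew Schur function formula for the leading term of the Hopf link \cite{Zh} reads
\[
S(f)=M\big((\tau f)[\by-1/z]\big),\qquad M(f)=\Exp(-\by/z)\ \tau\big(\Exp(-\by/z)f\big).
\]
The shift $z\by\mapsto z\by-1$ is an automorphism of the integral symmetric functions. So is $\tau$, because up to sign it inserts a full twist into a closed braid, which preserves the number of components. Hence $M$ preserves integrality. For homogeneous $f$ we have $M(f)=\tau f+(\text{higher degree})$. So, arguing upward from the lowest degree, an element is integral if its image under $M\otimes M$ is. It follows that $F'$ is integral. Subtracting $F'$ and repeating proves the claim.

Finally, $\Psi(x)=\exp\sum_d(-1)^{d-1}p_d[z\bx_+]x^d/(d\{d\}^2)$ and $\{d\}^2\in\Z[z^2]$. So the coefficients of $\bra\ell\ket$ are $\Q(z^2)$-combinations of elements $z^cK$, with $K$ a link of $c$ components. Hence each $n_{\beta,\lambda,\mu}$ lies in $\Q(z^2)[a^{\pm1}]$. It also lies in $\Z[q^{\pm1/2},a^{\pm1}]$, so it lies in $\Z[z^2,a^{\pm1}]$. $\Box$

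\medskip

The link in Theorem~\ref{main} is not unique, as Lemma~\ref{cross} shows, and its components need not bound actual holomorphic discs. The proof therefore does not identify the $N_{\beta,m}$ with counts of embedded curves for a single $J$. It would be interesting to find such a description, and to determine for which pairs one finite link works for all $E$.

\end{document}
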